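\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\LR}{\Lambda^+_{\R}}
\newcommand{\tb}{\mathbin{\widetilde\boxtimes}}
\newcommand{\tx}{\mathbin{\widetilde\times}}

\begin{document}

\title{A Satake Isomorphism for Real Loop Groups at the Critical Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
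\maketitle

\section{Introduction}

The unramified representations of a split $p$-adic group are controlled by its spherical Hecke algebra, which the Satake isomorphism describes through the Langlands dual group. In this work we prove a Satake isomorphism for the loop group $G(\R((t)))$ at the critical level. Here $G$ is any connected semisimple algebraic group over $\R$, so complex loop groups are included by restriction of scalars.

Our starting point is \cite{DZ}, where Dai and Zhu let a central extension of $SL_n(\R((t)))$ act by integral operators on Schwartz functions. For the pair $(SL_n,SL_n)$ the dual of their representation has the critical level. It contains functionals fixed by $SL_n(\R[[t]])$, such as evaluation at $0$. The natural operators on such functionals are the $G(\R[[t]])$-invariant distributions on the real affine Grassmannian. They form a convolution algebra $\cH$, defined in Section 2. It is also the natural local Hecke algebra for the analytic Langlands correspondence \cite{EFK1,EFK2,GW}. The question of a spherical Hecke algebra for groups over $\C((t))$ is raised by Frenkel in \cite[\S3.2]{Fr}.

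Two families of elements of $\cH$ are known. The distributions supported at the base point form the Feigin--Frenkel center \cite{FF}
\[
\z=\C[\,\partial^k u_i\mid 1\le i\le \mathrm{rank}\,G,\ k\ge0\,].
\]
This is the ring of functions on opers $\partial_t+p_{-1}+\sum u_i(t)p_i$ on the formal disc for the dual group $G^\vee$, where $p_{-1}+\sum\C p_i$ is the Kostant slice. The second family consists of the measures $T_\lambda$ on Schubert varieties, introduced over non-archimedean fields by Braverman and Kazhdan \cite{BK1,BK2}. They give the Hecke operators of \cite{EFK1}. The index $\lambda$ runs over the monoid $\LR$ of dominant coweights of a maximal split torus of $G$. To our knowledge, $\cH$ has not been determined for any noncompact $G$.

Two small cases show what to expect. For $PGL_2(\R)$ the first Hecke operator $T$ is an integral over $\R\mathbb P^1$. We find $\cH=\z[T,\partial T]$, where $\partial$ is the infinitesimal translation of $t$ and $\partial^2T=uT$. The commutator $[T,\partial T]$ vanishes because $\chi(\R\mathbb P^1)=0$. For $PGL_3(\R)$ the two basic operators satisfy adjoint equations of order three. Their invariant pairing is a nonzero constant because $\chi(\R\mathbb P^2)=1$, and $\cH=\z\otimes\C[SL_3/SL_2]$.

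To state the general result, call a set $J$ of nodes of the Satake diagram of $G$ a \emph{subdiagram} if it is Galois stable and contains every black node adjacent to it. It is then the Satake diagram of an adjoint real group $G_J$. Write $\alpha_i$ for the simple roots of $G^\vee$ in $J$, in the Bourbaki numbering, and $V_\lambda$ for the irreducible $G^\vee$-module of highest weight $\lambda$.

\begin{theorem}\label{main}
The algebra $\cH$ is commutative. There is an affine spherical $G^\vee$-variety $X=X(G)$ and an isomorphism of algebras
\[
\cH\;\cong\;\z\otimes\C[X],\qquad \C[X]=\bigoplus_{\lambda\in\LR}V_\lambda .
\]
It takes $T_\lambda$ to a highest weight vector of $V_\lambda$, and it takes $\partial$ to
\begin{equation}\label{oper}
\partial\otimes1+1\otimes p_{-1}+\sum u_i\otimes p_i .
\end{equation}
If $G$ is adjoint, $X$ is the unique affine spherical variety with weight monoid $\LR$ whose spherical roots are, up to positive multiples, the elements $\sigma_J$ for the following subdiagrams $J$:
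\[
\begin{array}{l|l}
\mathrm{Lie}\,G_J&\sigma_J\\ \hline
\mathfrak{sl}_3(\R),\ \text{split } G_2&\alpha_1+\alpha_2\\
\mathfrak{so}(2n-1,1),\ n\ge2&2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n\\
\mathfrak{so}(2n-1,2),\ n\ge2&\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n\\
\mathfrak{su}(n,1),\ n\ge 2\text{ even}&\alpha_1+\dots+\alpha_n
\end{array}
\]
In general $X(G)$ is the quotient of $X(G_{\rm ad})$ by the kernel of $(G_{\rm ad})^\vee\to G^\vee$.
\end{theorem}

Thus a character of $\cH$ is an oper on the disc together with a horizontal section of the associated bundle with fiber $X$. For a complex group $H$, the variety $X$ is the dual group $H^\vee$ itself. For a split group it is a model variety, and for split $E_8$ it is the closure of a nilpotent orbit of dimension $128$.

The proof uses the geometric Satake equivalence \cite{MV} and the theorem of Beilinson and Drinfeld \cite{BD} relating it to opers. The idea of treating a distribution as a homomorphism from a holonomic $D$-module is Kashiwara's \cite{Ka}. The oper equation for the first Hecke operator of $PGL_n$ was proved in \cite{EFK1}. The collision of two conjugate points used in Section 4 is suggested by the study of real ovals for $PGL_2$ in \cite{EFK2,GW}. Nadler's real Satake equivalence \cite{N} is a different construction: it produces a subgroup of $G^\vee$ from perverse sheaves on the real Grassmannian.

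Section 2 defines $\cH$. In Section 3 we prove that $\cH=\z\otimes A$ for a $G^\vee$-algebra $A$. In Section 4 we describe $A$ by real cycles and prove that it is commutative. Section 5 determines the spherical roots, and Section 6 gives examples.

\section{The Spherical Hecke Algebra}

Put $F=\R((t))$ and $R=\R[[t]]$. Let $\Gr$ be the affine Grassmannian of $G$, an ind-scheme over $\R$. Perverse sheaves and $D$-modules are taken on its complexification. For a dominant coweight $\lambda$, let $\Gr^\lambda$ be the $G[[t]]$-orbit of $t^\lambda$, and let $Y_\lambda$ be its closure. The variety $Y_\lambda$ has dimension $d_\lambda=\langle2\rho,\lambda\rangle$ and strata of even codimension. It is normal with rational singularities \cite[8.2.2]{Ku}. The orbit $\Gr^\lambda$ meets $\Gr(\R)$ exactly when $\lambda\in\LR$. In that case $\Gr^\lambda(\R)$ is a connected manifold of dimension $d_\lambda$ \cite{N}.

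We recall the Pfaffian line bundle \cite[\S4]{BD}. Give $\g\otimes F$ the form $\mathrm{Res}\,(a,b)\,dt$, where $(\ ,\ )$ is the Killing form. Let $\mathbb S$ be the spin module generated by a vector killed by $\g_R=\g\otimes R$. The group $G(F)$ acts projectively on $\mathbb S$. This defines a central extension $\widehat G$ by $\R^*$, split over $G(R)$.

For $g\in\Gr$, let $\cL_g\subset\mathbb S$ be the line killed by $\mathrm{Ad}(g)\g_R$. We obtain a closed embedding $\Gr\subset\mathbb P(\mathbb S)$ with $\cL=\mathcal O(-1)$. The line $\cL_g$ is the determinant of $\mathrm{Ad}(g)\g_R/(\g_R\cap \mathrm{Ad}(g)\g_R)$. This quotient is dual to the tangent space of the orbit through $g$. Hence there is a $G[[t]]$-equivariant isomorphism
\begin{equation}\label{can}
\cL|_{\Gr^\lambda}\cong\omega_{\Gr^\lambda}.
\end{equation}

Give $\g t^j$ degree $-j$ in the loop algebra and degree $-j-\frac12$ in the Clifford algebra. This lifts a double cover of loop rotation to $\cL$. As a section of $\omega\otimes\cL^{-1}$, the isomorphism (\ref{can}) has degree $-d_\lambda/2$. The vector field $\partial=-d/dt$ on $\Gr$ also lifts to $\cL$.

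On $\Gr(\R)$ write $|\cL|=\cL\otimes\epsilon$, where $\epsilon$ is the orientation local system of the real line bundle $\cL$. A closed subscheme $Y\subset\Gr$ of finite type lies in a finite dimensional projective space $Z\subset\mathbb P(\mathbb S)$. Let $\cU_Y$ be the space of continuous functionals on $C^\infty(Z(\R),|\cL|)$ annihilated by the ideal sheaf of $Y$. It does not depend on $Z$. Put
\[
\cU=\bigcup_Y\cU_Y,\qquad \cH=\cU^{G(R)} .
\]
The group $\widehat G$ acts on $\cU$, and a central element $c$ acts by $|c|^{-1}$. This is the critical level. The distributions supported at the base point form the vacuum module.

Let $\pi:\Gr\tx\Gr\to\Gr$ be the convolution map. We have $\pi^*\cL=\cL\tb\cL$. For $u\in\cU$ and $h\in\cH$, form $u\boxtimes h$ in local trivializations of the first projection $\Gr\tx\Gr\to\Gr$. Since $h$ is invariant, these glue to a distribution $u\tb h$. Define
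\[
u*h=\pi_*(u\tb h).
\]
Equivalently, $\langle u*h,f\rangle$ is the value of $u$ on the section $g\mapsto\langle gh,f\rangle$. This makes $\cH$ an associative algebra, whose unit is the delta function at the base point.

\begin{lemma}\label{measure}
For $\lambda\in\LR$, the integral $T_\lambda(f)=\int_{\Gr^\lambda(\R)}f$ defined by (\ref{can}) converges absolutely. It is a positive measure, and it is an element of $\cH$ of degree $-d_\lambda/2$.
\end{lemma}

\begin{proof}
A local generator of $\cL$ on $Y_\lambda$ gives a top form on $\Gr^\lambda$. Since $Y_\lambda$ has rational singularities, this form extends regularly to a resolution defined over $\R$. So $f$ pulls back to a continuous density on a compact manifold. The invariance and the degree come from those of (\ref{can}).
\end{proof}

\section{Invariant Distributions and $D$-Modules}

Let $\mathrm{Sat}$ be the category of $G[[t]]$-equivariant coherent right $D$-modules on $\Gr$. It is semisimple, with simple objects $\IC_\lambda$. Under convolution it is equivalent to $\mathrm{Rep}\,G^\vee$ \cite{MV}; write $M_V$ for the object attached to $V$. The commutativity constraint given by fusion corresponds on $V_\lambda\otimes V_\mu$ to the flip multiplied by $(-1)^{d_\lambda d_\mu}$. We need the following known result.

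\begin{theorem}[{\cite{FF}, \cite[\S5]{BD}; see also \cite{R}}]\label{BD}
Put $\cV(M)=\Gamma(\Gr,M\otimes\cL^{-1})^{G[[t]]}$. Then $\cV(\IC_0)=\z$. The products $v_1*v_2=\pi_*(v_1\tb v_2)$ make $\cV$ a tensor functor from $\mathrm{Sat}$ to $\z$-modules, and there is an isomorphism of tensor functors
\[
\cV(M_V)\cong\z\otimes V .
\]
The operator $\partial$ acts by (\ref{oper}). A vector of weight $\mu$ in $V$ has degree $-\langle\rho,\mu\rangle$, and the generators of $\z$ have positive degrees.
\end{theorem}

In these references $\cV(M)$ is written as $\Hom(\mathbb V,M*\mathbb V)$, with $\mathbb V$ the vacuum module, and the product is composition. We have used the canonical form of an oper to trivialize the universal $G^\vee$-bundle.

Next we regard distributions as a $D$-module. For $Z$ as above and a Zariski open $U\subset Z_\C$, consider the $\epsilon$-twisted distributional densities on $U\cap Z(\R)$ that extend to $Z(\R)$. By the \L ojasiewicz inequality they form a quasi-coherent right $D$-module on $Z_\C$. The distributions killed by the ideal of a smooth real subvariety are the distributions on that subvariety. Hence, by Kashiwara's equivalence, the submodule supported on $Y$ is a $D$-module on $Y$ independent of $Z$. The union over $Y$ is a $D$-module $\cB$ on $\Gr$, and
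\[
\cU=\Gamma(\Gr,\cB\otimes\cL^{-1}).
\]
For $M\in\mathrm{Sat}$ put $\Sol(M)=\Hom_D(M,\cB)$.

\begin{lemma}\label{sol}
The space $\Sol(\IC_\lambda)$ has dimension one if $\lambda\in\LR$, and is zero otherwise. Its elements are $G(R)$-equivariant. Evaluation gives an isomorphism
\begin{equation}\label{dec}
\bigoplus_\lambda\cV(\IC_\lambda)\otimes\Sol(\IC_\lambda)\longrightarrow\cH .
\end{equation}
\end{lemma}

\begin{proof}
A nonzero $\phi:\IC_\lambda\to\cB$ is injective. So it stays nonzero after we remove $Y_\lambda\setminus\Gr^\lambda$. There it is a homomorphism from $\omega_{\Gr^\lambda}$ to the twisted distributions on the real points of $\Gr^\lambda$. This forces $\lambda\in\LR$. Such a homomorphism is a locally constant section of $\epsilon$ tensored with the orientation sheaf. By (\ref{can}) this local system is equivariantly trivial. Since $\Gr^\lambda(\R)$ is connected, $\dim\Sol(\IC_\lambda)\le1$ and $\phi$ is equivariant.

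It follows that (\ref{dec}) takes values in $\cH$. It is injective because $\bigoplus\IC_\lambda\otimes\Sol(\IC_\lambda)\to\cB$ is injective.

Let $h\in\cH$, viewed as a map $\cL\to\cB$ on some $G[[t]]$-stable $Z$. The $D$-module $M$ generated by its image is a quotient of the $\g[[t]]$-coinvariants of $\cL\otimes D_Z$. The latter module is coherent and equivariant. As $G_\C[[t]]$ is connected, $M$ is equivariant too. It is supported on $\Gr$, so $M\in\mathrm{Sat}$ and $h\in\cV(M)$. Semisimplicity now shows that (\ref{dec}) is onto.

Finally, the module generated by $T_\lambda$ has support $Y_\lambda$. It therefore contains $\IC_\lambda$, and $\Sol(\IC_\lambda)\neq0$.
\end{proof}

Let $\phi_\lambda\in\Sol(\IC_\lambda)$ be the generator given by the trivialization in the proof. Define a $G^\vee$-module
\[
A=A(G)=\bigoplus_{\lambda\in\LR}A_\lambda,\qquad A_\lambda=V_\lambda\otimes\Sol(\IC_\lambda).
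\]
Then $\Hom_{G^\vee}(V,A)=\Sol(M_V)$.

For $\phi_i\in\Sol(M_i)$, equivariance allows us to form $\phi_1\tb\phi_2$ on $\Gr\tx\Gr$. Take its direct image under $\pi$ and compose with push-forward of distributions. This gives $\phi_1*\phi_2\in\Sol(M_1*M_2)$. The operation is natural and associative, so it makes $A$ a $G^\vee$-algebra.

\begin{prop}\label{alg}
There is an isomorphism of algebras $\cH\cong\z\otimes A$. It takes $\partial$ to (\ref{oper}), and $T_\lambda$ to a highest weight vector of $A_\lambda$.
\end{prop}

\begin{proof}
Theorem \ref{BD} and (\ref{dec}) give a linear isomorphism. For $v_i\in\cV(M_i)$ we have
\[
(\phi_1*\phi_2)(v_1*v_2)=\pi_*\big(\phi_1(v_1)\tb\phi_2(v_2)\big)=\phi_1(v_1)*\phi_2(v_2),
\]
so it is multiplicative. Homomorphisms of $D$-modules commute with vector fields, so it respects $\partial$ and the degree.

By its support, $T_\lambda$ lies in $\bigoplus_{\mu\le\lambda}\z\otimes A_\mu$. The part of degree $-d_\lambda/2$ in this sum is the highest weight line of $1\otimes A_\lambda$. Now apply Lemma \ref{measure}.
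\end{proof}

\section{Real Cycles and Commutativity}

We identify objects of $\mathrm{Sat}$ with their de Rham complexes, which are perverse sheaves. For such a sheaf $\cF$ put
\[
\Psi(\cF)=H^0(\Gr(\R),\cF\otimes\epsilon).
\]
On a boundary stratum of dimension $d$, the stalks of $\IC_\lambda$ lie in degrees $\le-d-2$. This follows from the support condition and parity vanishing. The real points of that stratum have dimension at most $d$. So the boundary contributes only in degrees $\le-2$. Hence the cohomology on $\Gr(\R)$ vanishes in positive degrees, with any local system in place of $\epsilon$, and
\begin{equation}\label{top}
\Psi(\IC_\lambda)=H_c^{d_\lambda}(\Gr^\lambda(\R),\epsilon).
\end{equation}
For $\lambda\in\LR$ this is a line, spanned by the class of a point, and $G(R)$ acts trivially on it. For other $\lambda$ it is zero. The same degree count applies to $Y_\lambda\tx Y_\mu$.

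Restriction from $\pi^{-1}(\Gr(\R))$ to the real points gives
\begin{equation}\label{Delta}
\Delta:\Psi(\cF*\cG)\to H^0\big((\Gr\tx\Gr)(\R),(\cF\tb\cG)\otimes\epsilon\big)=\Psi(\cF)\otimes\Psi(\cG).
\end{equation}
The equality is the Leray spectral sequence of the first projection in its top degree.

\begin{lemma}\label{dual}
There is a natural isomorphism $\Sol(\cF)\cong\Psi(\cF)^*$, under which $\phi_\lambda$ is integration over $\Gr^\lambda(\R)$. The product on $\Sol$ is the transpose of $\Delta$.
\end{lemma}

\begin{proof}
Apply the de Rham functor to $\phi\in\Sol(\cF)$ and twist by $\epsilon$. We get a map from $\cF|_{Z(\R)}\otimes\epsilon$ to the complex of currents on $Z(\R)$, with $0$-currents in degree $0$. Evaluating $0$-currents on the function $1$ gives a functional on $\Psi(\cF)$. For $\phi_\lambda$ it is integration on (\ref{top}). So the map is bijective for simple objects, and hence for all objects.

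The de Rham functor commutes with external products and proper direct images. It takes push-forward of distributions to push-forward of currents. Thus the functional of $\phi_1*\phi_2$ is obtained by restricting to $(\Gr\tx\Gr)(\R)$ and applying the functional of $\phi_1\tb\phi_2$. This is the last assertion.
\end{proof}

We now let two points move. Over $(x,y)\in\mathbb A^2$ the Beilinson--Drinfeld Grassmannian carries the fusion sheaf $\cF_1\circ\cF_2$. Its fibers are $\cF_1\boxtimes\cF_2$ for $x\ne y$, and $\cF_1*\cF_2$ for $x=y$. The Grassmannian and its Pfaffian line bundle depend only on the divisor $x+y$. They have a real structure when this divisor is real. We use the two paths
\[
\text{(a)}\quad(x,y)=(s,-s),\qquad\qquad \text{(b)}\quad(x,y)=(is,-is),\qquad\qquad s\ge0 .
\]
On either path, let $\Psi_s$ be $H^0$ of the real points of the fiber, with coefficients twisted by $\epsilon$. By proper base change these are the stalks of a sheaf on $[0,\infty)$, which is constant for $s>0$. So there is a natural map $\Psi_0\to\Psi_s$.

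\begin{prop}\label{comm}
The algebra $A$ is commutative, and $X(G)=\mathrm{Spec}\,A$ is an affine spherical variety.
\end{prop}

\begin{proof}
Let $\lambda,\mu\in\LR$ and use path (a). The sheaf $\IC_\lambda\circ\IC_\mu$ is the direct image from a family of convolution varieties, taken in either order. Each order gives, by restriction to real points and integration, a map from the sheaf $\Psi_s$ to the constant sheaf $\C$.

For $s>0$, both maps are integration over the connected manifold $\Gr^\lambda(\R)\times\Gr^\mu(\R)$, up to sign. So they agree up to sign at $s=0$ also. There they are $\phi_\lambda*\phi_\mu$ and $\phi_\mu*\phi_\lambda$, compared by the fusion constraint.

It follows that $ab=\pm ba$ for $a\in A_\lambda$ and $b\in A_\mu$, with a sign depending only on $\lambda,\mu$. Both $T_\lambda*T_\mu$ and $T_\mu*T_\lambda$ are nonzero positive measures. So the sign is $+$.

Let $N^\vee$ be the maximal unipotent subgroup of $G^\vee$. We have also shown that $A^{N^\vee}=\bigoplus\C T_\lambda$ is isomorphic to $\C[\LR]$, a finitely generated normal domain. These three properties pass from $A^{N^\vee}$ to $A$ \cite{P}. Since $A$ is multiplicity free, $X(G)$ is spherical.
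\end{proof}

The Grassmannian of $G$ is a union of components of that of $G_{\rm ad}$. So $A(G)\subset A(G_{\rm ad})$ is the sum of those $A_\lambda$ with $\lambda$ a coweight of $G$. This proves the last sentence of Theorem \ref{main}.

Path (b) compares $G$ with $G'=\mathrm{Res}_{\C/\R}G_\C$, whose dual group is $G^\vee\times G^\vee$. Define $\bar\lambda$ by requiring that complex conjugation take $\Gr^\lambda$ to $\Gr^{\bar\lambda}$. Then $A(G')=\bigoplus_\lambda V_\lambda\boxtimes V_{\bar\lambda}$, summed over all dominant $\lambda$.

\begin{prop}\label{spec}
There is a morphism $m:X(G)\to X(G')$, equivariant for the diagonal $G^\vee$. If $G$ is split, then $m^*$ is nonzero on $V_{2\lambda}\subset V_\lambda\otimes V_\lambda$ for every $\lambda$.
\end{prop}

\begin{proof}
On path (b), the fiber at $s>0$ is the Grassmannian of $G'$, with its real structure and its Pfaffian line bundle. By Lemma \ref{dual}, the transpose of $\Psi_0\to\Psi_s$ is a natural map
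\[
\Hom_{G^\vee\times G^\vee}(V_1\boxtimes V_2,A(G'))\to\Hom_{G^\vee}(V_1\otimes V_2,A(G)).
\]
It comes from a $G^\vee$-linear map $m_0:A(G')\to A(G)$ with $m_0(1)=1$.

The construction (\ref{Delta}) applies to the whole family. The fiber cohomology in its Leray spectral sequence is pulled back from $[0,\infty)$, since the structure group acts trivially on each stalk $\Psi_s$. Thus $\Delta$ is a map of sheaves on $[0,\infty)$, and it commutes with $\Psi_0\to\Psi_s$. Also
\[
(\cF_1\circ\cF_2)*(\cG_1\circ\cG_2)\cong(\cF_1*\cG_1)\circ(\cF_2*\cG_2).
\]
At $s=0$ this isomorphism exchanges $\cF_2$ and $\cG_1$ by the fusion constraint. Therefore
\[
m_0(ab)=(-1)^{d_\lambda d_\mu}m_0(a)m_0(b)
\]
for $a\in V_\lambda\boxtimes V_{\bar\lambda}$ and $b\in V_\mu\boxtimes V_{\bar\mu}$. Multiply $m_0$ by $i$ on the summands with $d_\lambda$ odd. The result is an algebra homomorphism $m^*$.

Suppose $G$ is split. The support of $\IC_\lambda\circ\IC_\lambda$ is smooth over the base along the orbit $\Gr^{2\lambda}$ in the special fiber. So the class of a real point of this orbit extends to the class of a real point in nearby fibers. This says that $\Psi_0(\IC_{2\lambda})\to\Psi_s$ is nonzero.
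\end{proof}

\section{The Spherical Roots}

In this section $G$ is adjoint. Then $\LR$ is freely generated by the sums of fundamental coweights over the Galois orbits of white nodes. A \emph{tail} of $X$ is an element $\lambda+\mu-\nu$ such that $A_\nu\subset A_\lambda A_\mu$. The spherical roots generate the extremal rays of the cone spanned by the tails. We use three facts about affine spherical varieties.

\medskip
\noindent (S1) The weight monoid and the cone of tails determine the variety (\cite{Lo}; see also \cite{AC}).

\medskip
\noindent (S2) If all tails are zero, the variety is called horospherical. It then has a fixed point, and a point of its dense orbit is fixed by $N^\vee$ (Vinberg and Popov; see \cite[\S2.4]{AC}).

\medskip
\noindent (S3) Up to a positive multiple, each spherical root is in the following list \cite{BL,AC}. The roots in the last column must be orthogonal to the weight monoid. In the case $A_1\times A_1$ the two coroots must agree on the weight monoid.
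\[
\begin{array}{l|l|l}
\text{support}&\text{spherical root}&\\ \hline
A_n,\ n\ge1&\alpha_1+\dots+\alpha_n&\alpha_2,\dots,\alpha_{n-1}\\
A_1\times A_1&\alpha+\alpha'&\\
B_n,\ n\ge2&\alpha_1+\dots+\alpha_n&\alpha_2,\dots,\alpha_{n-1}\\
B_3&\alpha_1+2\alpha_2+3\alpha_3&\alpha_1,\alpha_2\\
C_n,\ n\ge3&\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n&\alpha_3,\dots,\alpha_n\\
D_n,\ n\ge3&2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n&\alpha_2,\dots,\alpha_n\\
F_4&\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4&\alpha_1,\alpha_2,\alpha_3\\
G_2&\alpha_1+\alpha_2&\\
G_2&2\alpha_1+\alpha_2&\alpha_2
\end{array}
\]

We first make the condition $A_\nu\subset A_\lambda A_\mu$ local. Fix $\lambda,\mu,\nu\in\LR$ with $\nu\le\lambda+\mu$, and put $e=\langle\rho,\lambda+\mu-\nu\rangle$. Let $W\subset Y_{\lambda+\mu}$ be the standard transversal slice at $t^\nu$. It is the intersection with the orbit of $t^\nu$ under $\ker(G[t^{-1}]\to G)$, and loop rotation contracts it to $t^\nu$. Let $\widetilde W$ and $Q$ be the inverse images of $W$ and $t^\nu$ in $Y_\lambda\tx Y_\mu$.

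Near $t^\nu$, the map $\pi$ is the product of $\widetilde W\to W$ with a neighborhood of $t^\nu$ in $\Gr^\nu$. This decomposition comes from the $G[[t]]$-action and respects real structures. So $W$ and $\widetilde W$ are normal of dimension $2e$. They are connected, hence irreducible.

Let $\widetilde W^\circ$ be the open stratum. Both $\cL$ and the normal bundle of the slice are equivariant bundles on the cone $W$. So they are isomorphic to the constant bundles given by their fibers at $t^\nu$. Hence (\ref{can}) gives a nowhere vanishing real algebraic top form $\Omega$ on $\widetilde W^\circ$. Its weight under loop rotation is, up to sign,
\[
(d_\lambda+d_\mu-d_\nu)/2=e .
\]
Such a form is unique up to a constant. Indeed, a unit on $\widetilde W^\circ$ extends to $\widetilde W$ and descends to the cone $W$, where it is constant.

A class $\xi\in H^0_Q(\widetilde W,\IC)$ restricts to
\[
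H^0_c(\widetilde W(\R),\IC)=H_c^{2e}(\widetilde W^\circ(\R)).
\]
Let $\int\xi$ be its integral for the orientation $\Omega$. The morphisms $\IC_\nu\to\IC_\lambda*\IC_\mu$ correspond bijectively to the classes $\xi$. Such a morphism sends the class of the point $t^\nu$ in (\ref{top}) to its product with $\xi$. By Lemma \ref{dual},
\begin{equation}\label{crit}
A_\nu\subset A_\lambda A_\mu\quad\Longleftrightarrow\quad \textstyle\int\xi\ne0\ \text{ for some }\xi .
\end{equation}

\begin{lemma}\label{levi}
{\rm (i)} Every tail has even height $e$.

{\rm (ii)} For a subdiagram $J$, the tails of $X(G)$ supported on $J$ are exactly the tails of $X(G_J)$.
\end{lemma}

\begin{proof}
(i) The rotation $t\mapsto-t$ lies in the connected group $\C^*$, so it fixes $\xi$. It preserves $\widetilde W(\R)$ and multiplies $\Omega$ by $(-1)^e$. Thus $\int\xi=(-1)^e\int\xi$.

(ii) We adapt the Levi lemma of \cite{MOV}. Let $L$ be the standard Levi subgroup of $G_\C$ with diagram $J$. It is defined over $\R$. Suppose $\lambda+\mu-\nu$ is supported on $J$. The varieties $W$ and $\widetilde W$ for $L$ are closed subvarieties of those for $G$, of the same dimension $2e$. By irreducibility they are equal. They are also unchanged on passing from $L$ to its adjoint group $G_J$. Since $\Omega$ is unique up to a constant, (\ref{crit}) is the same condition for $G$ and for $G_J$.

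It remains to lift a triple of weights from $G_J$ to $G$. Give $\lambda$ and $\mu$ large coefficients at the white nodes outside $J$. Then the corresponding $\nu$ lies in $\LR$.
\end{proof}

\begin{lemma}\label{cand}
Every spherical root of $X(G)$ is a positive multiple of one of the $\sigma_J$ in Theorem \ref{main}.
\end{lemma}

\begin{proof}
A spherical root lies in the span of $\LR$. So it is Galois invariant and orthogonal to the black roots, and its support $J$ is a subdiagram. The nodes in the last column of (S3) are black. The nodes not orthogonal to the spherical root are white. The type of $G_J$ is dual to the listed type. Comparing with the Satake diagrams gives the following.

Type $A_n$ gives $\mathfrak{sl}_3(\R)$ or $\mathfrak{su}(n,1)$. In type $A_1\times A_1$ the condition on coroots forces the two nodes to be conjugate, which gives $\mathfrak{sl}_2(\C)=\mathfrak{so}(3,1)$. Types $C_n$ and $D_n$ give $\mathfrak{so}(2n-1,2)$ and $\mathfrak{so}(2n-1,1)$. In type $B_n$, the group $G_J$ is of type $C_n$ with white first node, so it is split. Hence $n=2$, which gives $\mathfrak{so}(3,2)$. The first $G_2$ row gives the split form.

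The remaining rows would require $C_3$ with only the last node white, $F_4$ with a black $C_3$, or $G_2$ with exactly one black node. None of these is a Satake diagram.

We must still exclude $\mathfrak{su}(n,1)$ with $n$ odd. By Lemma \ref{levi} we may take $G=G_J$. If $n=1$, the commutative algebra $A$ is generated by the two-dimensional representation. So $X=\C^2$, which is horospherical.

If $n\ge3$, then $\LR$ is generated by the highest root $\theta$ of $SL_{n+1}$. Suppose $X$ is not horospherical. By (S1) it is then the variety of idempotent matrices of rank one. The traceless part $x$ of such a matrix satisfies $x^2=\frac{n-1}{n+1}x+\mathrm{const}$. So $A_\theta\subset A_\theta A_\theta$. This gives a tail of odd height $n$, contrary to Lemma \ref{levi}.
\end{proof}

We now show that each $\sigma_J$ occurs. No diagram in Theorem \ref{main} contains another one as a proper subdiagram. By Lemmas \ref{levi} and \ref{cand}, it is therefore enough to prove that $X(G_J)$ is not horospherical.

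\begin{lemma}\label{euler}
If $\g$ is $\mathfrak{sl}_3(\R)$ or $\mathfrak{so}(2n-1,1)$ with $n\ge2$, then $X(G)$ is not horospherical.
\end{lemma}

\begin{proof}
There is a minuscule $\lambda\in\LR$ for which $Y_\lambda(\R)$ is $\R\mathbb P^2$ or $S^{2n-2}$, respectively. Take $\mu=-w_0\lambda$ and $\nu=0$. Then $\widetilde W=T^*Y_\lambda$, and $Q$ is the zero section. Let $\xi$ be its Thom class.

Over $Y_\lambda(\R)$ this bundle is $E\oplus iE$, with $E=T^*Y_\lambda(\R)=\widetilde W(\R)$. The restriction of $\xi$ to $E$ is the Thom class of $E$ times the Euler class of $iE$. Hence $\int\xi=\pm\chi(Y_\lambda(\R))\ne0$.
\end{proof}

The case $\mathfrak{so}(3,1)$ completes the proof of Theorem \ref{main} for complex groups, since no other diagram in the table occurs for them. We use this for the remaining cases.

These remaining groups are inner forms of compact groups, so $\bar\lambda=-w_0\lambda$. The variety $X(G')$ then has weights $(\lambda,-w_0\lambda)$ and spherical roots $(\alpha,-w_0\alpha)$. By (S1) it is $G^\vee$ with its two-sided action. So Proposition \ref{spec} gives a morphism
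\[
m:X(G)\to G^\vee
\]
which is equivariant for conjugation.

\begin{lemma}
If $G$ is split of type $G_2$, then $X(G)$ is not horospherical.
\end{lemma}

\begin{proof}
Otherwise, by (S2), $m$ sends a point of the dense orbit into the centralizer of $N^\vee$. This centralizer is the root subgroup of the highest root $\theta$. So $m$ factors through the exponential of the closure of the minimal nilpotent orbit. The coordinate ring of that closure contains only the modules $V_{k\theta}$. But $m^*$ is nonzero on a copy of $V_{2\lambda}$ for every dominant $\lambda$.
\end{proof}

\begin{lemma}
If $\g$ is $\mathfrak{so}(2n-1,2)$ with $n\ge2$, or $\mathfrak{su}(n,1)$ with $n\ge2$ even, then $X(G)$ is not horospherical.
\end{lemma}

\begin{proof}
Let $\lambda$ be the minuscule coweight corresponding to the standard representation $V$ of $G^\vee$. The invariants in $V_\lambda\otimes V_{\bar\lambda}\subset\C[G^\vee]$ are spanned by the character $\tau$ of $V$ or of its dual. The invariant function $m^*\tau$ is a constant. We compute it.

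Consider the smooth family of convolution varieties $Y_\lambda\tx Y_{\bar\lambda}$ along path (b). Let $\widetilde W_s$ be the open subset where the resulting $G$-bundle on $\mathbb P^1$ is trivial. It is an affine space bundle over $Y_\lambda$. The Pfaffian section trivializes $\cL$, and hence $\epsilon$, on this open family.

For $s=0$ we have $\widetilde W_0=T^*Y_\lambda$. The invariant line in $V_\lambda\otimes V_{\bar\lambda}$ corresponds to the Thom class of the zero section. For $s>0$, the points of $\widetilde W_s$ are the loops
\[
\left(\frac{t-is}{t+is}\right)^{\eta},\qquad \eta\text{ a cocharacter conjugate to }\lambda .
\]
Such a loop is real exactly when $i\eta\in\g$. So $\widetilde W_s$ is the complex adjoint orbit $O$ of $i\lambda$, with real locus $O\cap\g$. All units on $O$ are constant. Hence the orientation of $O\cap\g$ given by (\ref{can}) is the Kirillov--Kostant orientation, up to one overall sign.

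The zero section of $\widetilde W_0$ deforms to a section of $O\to Y_\lambda$. Any two sections are homotopic, and the orbit $O_c$ of a compact form $G_c$ is one of them. By the construction of $m$ we obtain
\begin{equation}\label{trace}
|m^*\tau|=\gamma\,|I(G)|,
\end{equation}
where $I(G)$ is the intersection number of $O\cap\g$ and $O_c$ in $O$.

The constant $\gamma$ compares $\tau$ with the invariant vector given by the Thom class and the generator $\phi_{(\lambda,\bar\lambda)}$. It is the same for $G$ and for $G_c$. Indeed, the real structures defining $G'$ and $G_c'$ are conjugate by an inner automorphism of $G_\C\times G_\C$. Inner automorphisms act trivially on the Satake category. So $A(G')\cong A(G_c')$ as $G^\vee\times G^\vee$-algebras, with the same generators $\phi_{(\lambda,\bar\lambda)}$.

Choose $G_c$ to contain a compact Cartan subgroup $C$ of $G(\R)$. We compute $I(G)$ by localization for $C$. The fixed points are the $i\eta$, with $\eta$ in the Weyl group orbit of $\lambda$. At $i\eta$, each of the two submanifolds has one tangent plane for each root $\beta$ of $G$ with $\langle\beta,\eta\rangle=1$. The Kirillov--Kostant orientations give these two planes equal weights if $\beta$ is compact, and opposite weights if $\beta$ is noncompact. The complex tangent space of $O$ has the weights $\pm\beta$. Therefore
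\[
I(G)=\pm\sum_{\eta}(-1)^{n(\eta)},
\]
where $n(\eta)$ is the number of noncompact roots $\beta$ with $\langle\beta,\eta\rangle=1$.

For $G_c$ this sum is $\dim V$. The variety $X(G_c)$ is a point, whose image under $m$ is central. So $|m^*\tau|=\dim V$ in that case, and $\gamma=1$.

For $\mathfrak{su}(n,1)$, the numbers $n(\eta)$ are $1$, occurring $n$ times, and $n$, occurring once. For $\mathfrak{so}(2n-1,2)$ they are $2n-1$, occurring twice, and $2$, occurring $2n-2$ times. Under our hypotheses both parities occur. By (\ref{trace}), $|m^*\tau|<\dim V$. So the image of $m$ contains no central element, and $X(G)$ has no fixed point. Now apply (S2).
\end{proof}

The cone of tails of $X(G)$ is thus generated by the $\sigma_J$. Each $\sigma_J$ is extremal, since its support contains the support of no other one. With (S1) and Propositions \ref{alg} and \ref{comm}, this proves Theorem \ref{main}.

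\section{Examples}

The following identifications come from (S1), by comparing weights and spherical roots. In every case $\dim X$ is the split rank of $G$ plus the dimension of a maximal unipotent subgroup of $G(\R)$. This is the dimension of the Riemannian symmetric space of $G(\R)$.

\medskip
\noindent{\it Compact groups.} Here $X$ is a point and $\cH=\z$.

\medskip
\noindent{\it Complex groups.} For a complex semisimple group $H$, the Hecke algebra of $H(\C((t)))$ is
\[
\z_H\otimes\overline{\z}_H\otimes\C[H^\vee].
\]
A character consists of a holomorphic oper, an antiholomorphic oper, and an element of $H^\vee$. In contrast with the $p$-adic case, that element is not taken up to conjugacy.

\medskip
\noindent{\it Split groups.} Every irreducible representation of $G^\vee$ occurs once in $\C[X]$. For adjoint $G$ the spherical roots are the sums of two adjacent simple roots, as for Luna's model wonderful variety \cite{Lu}. For $PGL_{2k+1}(\R)$ we get $X=SL_{2k+1}/Sp_{2k}$. For split $E_8$ we get the closure of the model nilpotent orbit; see \cite{BGM} for its normality, weights and spherical roots.

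\medskip
\noindent{\it Other forms of type $A$.} For $PGL_n(\mathbb H)$ we get $X=SL_{2n}/Sp_{2n}$. For $PU(p,q)$ with $p>q$ the answer depends on a parity:
\[
X=\begin{cases}
\{x\in M_{p+q}(\C)\mid x^2=x,\ \mathrm{rank}\,x=q\},& p+q\text{ odd},\\
\{x\in M_{p+q}(\C)\mid x^2=0,\ \mathrm{rank}\,x\le q\},& p+q\text{ even}.
\end{cases}
\]

\medskip
Two questions are not treated here. We have not shown that every character of $\cH$ occurs in an irreducible representation of $\widehat G$. We also expect, but do not prove, that $X(G)$ gives the condition on spectral opers along a real oval of type $G$, extending the conditions in rank one of \cite{EFK2,GW}.

\end{document}
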